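\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\size}{\operatorname{size}}

\title[A bilinear Marcinkiewicz theorem]{A Marcinkiewicz theorem for bilinear Fourier multipliers with Lipschitz singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

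\begin{abstract}
We prove a bilinear Marcinkiewicz multiplier theorem in the whole Lacey--Thiele range. The symbol may jump across infinitely many non-degenerate Lipschitz curves, and the jumps need not be summable. In particular, the bilinear Littlewood--Paley square function for dyadic strips with sharp cutoffs is bounded. In the local $L^2$ range, bounded variation may be replaced by bounded $s$-variation exactly when $s<2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be the plane of all $\xi\in\R^3$ with $\xi_1+\xi_2+\xi_3=0$. A bounded function $m$ on $V$ defines a trilinear form $\Lambda_m$ and a bilinear operator $T_m$ on Schwartz functions by
\[
\Lambda_m(f_1,f_2,f_3)=\int_V m(\xi)\prod_{j=1}^3\widehat f_j(\xi_j)\,d\xi_1d\xi_2=\int_\R T_m(f_1,f_2)f_3 .
\]
Throughout the paper,
\[
1<p_1,p_2<\infty,\qquad \frac1p=\frac1{p_1}+\frac1{p_2}=1-\frac1{p_3},
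\]
and $\mathcal C(m)$ is the norm of $T_m:L^{p_1}\times L^{p_2}\to L^p$. The local $L^2$ range is given by $2<p_1,p_2,p_3<\infty$, and the Lacey--Thiele range by $p>2/3$.

The linear theory has two classical multiplier theorems. The theorem of Mikhlin and H\"ormander asks for smoothness of the symbol on each of the dyadic intervals $\pm[2^k,2^{k+1}]$. The theorem of Marcinkiewicz \cite{Mar} asks only for bounded variation on these intervals. It allows infinitely many jumps of unit size, and it contains the Littlewood--Paley inequality with sharp cutoffs. Coifman, Rubio de Francia and Semmes \cite{CRS} showed that bounded $2$-variation is enough.

The bilinear counterpart of the first theorem is well understood. Coifman and Meyer \cite{CM} treated symbols singular at a point. Lacey and Thiele \cite{LT97,LT99} bounded the bilinear Hilbert transform, whose symbol jumps across a line. Gilbert and Nahmod \cite{GN} and Muscalu, Tao and Thiele \cite{MTT} extended this to Mikhlin symbols singular along a non-degenerate line. Chen, Hsu and Lin \cite{CHL} replaced the line by finitely many non-degenerate Lipschitz curves. They obtained local $L^2$ bounds when the rescaled pieces of $m$ on Whitney balls are bounded in the Sobolev space $H^\sigma$ with $\sigma>1$. All these symbols are continuous away from finitely many curves.

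Much less is known about the second theorem. Grafakos and Kalton \cite{GK} showed that the Marcinkiewicz condition in the variables $\xi_1,\xi_2$ does not imply boundedness. For symbols $\mu(\xi_1-\xi_2)$, which have the modulation symmetry of the bilinear Hilbert transform, the question belongs to the bilinear Littlewood--Paley theory begun by Lacey \cite{La}. Bernicot bounded the square function with sharp cutoffs for equally spaced strips of equal width in the local $L^2$ range \cite{B11}, and recently treated arbitrary strips with an $\eps$-loss \cite{B26}. As noted in \cite{B26}, no estimate without loss was known for sharp cutoffs to strips of unequal width. This left open the case of dyadic strips, and with it the Marcinkiewicz theorem.

We prove both as consequences of a theorem in the geometric setting of \cite{CHL}. Distances are measured in the maximum norm. Fix $0<\delta\le1/2$. A \emph{curve} is a set $\Gamma\subset V$ which each coordinate projection $\pi_j$ maps onto $\R$, and which satisfies
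\begin{equation}\label{curve}
|\gamma_j-\gamma_j'|\ge\delta|\gamma-\gamma'|\qquad(\gamma,\gamma'\in\Gamma,\ j=1,2,3).
\end{equation}
Lines parallel to $(1,1,-2)$ are curves. By Lipschitz extension, the singular sets in \cite{CHL} lie in finite unions of curves for a suitable $\delta$. Put
\[
\kappa=\frac12+\sum_{j=1}^3\Big(\frac1{p_j}-\frac12\Big)_+ .
\]
Then $\kappa=1/2$ in the local $L^2$ range, and $\kappa<1$ exactly when $p>2/3$.

\begin{theorem}\label{main}
Let $p>2/3$ and $\eps>0$. Let $\Gamma$ be a union of $n_0$ curves, and let $n\ge1$. Suppose that for each $\beta\in V\setminus\Gamma$ there is a union $\Gamma_\beta$ of $n$ curves such that
\begin{equation}\label{hyp}
|\partial^\alpha m(\xi)|\le\dist(\xi,\Gamma\cup\Gamma_\beta)^{-|\alpha|},\qquad|\alpha|\le100,
\end{equation}
for all $\xi\in V\setminus\Gamma_\beta$ with $|\xi-\beta|<\frac12\dist(\beta,\Gamma)$. Then
\[
\mathcal C(m)\le C(p_1,p_2,\delta,n_0,\eps)\,n^{\kappa+\eps}.
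\]
\end{theorem}

The curves in $\Gamma_\beta$ may cross each other, and they may be chosen independently in different Whitney balls. The exponent $\kappa$ cannot be lowered. Since $\kappa<1$, the theorem can be summed over approximations by step functions.

\begin{corollary}\label{cor}
Let $p>2/3$.
\begin{enumerate}
\item[(a)] Let $\{\xi_2=A(\xi_1)\}$ be a curve, and let $1\le s<1/\kappa$. If $\mu$ is bounded and has uniformly bounded $s$-variation on the intervals $\pm[2^k,2^{k+1}]$, then $m(\xi)=\mu(\xi_2-A(\xi_1))$ satisfies $\mathcal C(m)<\infty$.
\item[(b)] Let $\ell_1,\ell_2$ be independent linear functionals on $V$, neither of which is a multiple of a coordinate $\xi_j$. Suppose that on each product of two intervals $\pm[2^k,2^{k+1}]$, the function $\mu$ is the distribution function of a complex measure of total variation at most one. Then $m=\mu(\ell_1,\ell_2)$ satisfies $\mathcal C(m)<\infty$.
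\item[(c)] If $m_k$ is the indicator function of $\{2^k\le|\xi_1-\xi_2|<2^{k+1}\}$, then
\[
\Big\|\Big(\sum_{k\in\Z}|T_{m_k}(f_1,f_2)|^2\Big)^{1/2}\Big\|_p\le C\|f_1\|_{p_1}\|f_2\|_{p_2}.
\]
\end{enumerate}
\end{corollary}

In the local $L^2$ range, (a) allows every $s<2$. In contrast with the linear theory, it fails for $s=2$. The hypothesis in (b) is the classical Marcinkiewicz condition in two variables. Thus the failure found in \cite{GK} disappears after any linear change of coordinates which avoids the three degenerate directions. Theorem \ref{main} also implies the main theorem of \cite{CHL}. This implication and the two sharpness statements are proved in Section \ref{sec:sharp}.

The conclusion of Theorem \ref{main} is false for $p<2/3$, already for Mikhlin symbols singular along one line; see the discussion in \cite{DP}. It is also false for a degenerate line, by an example of Kesler; see \cite{Va}. We do not treat the endpoint $p=2/3$ or lacunary families of higher order.

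\section{Overview of the proof}

We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $\delta$, $n_0$, $\eps$ and the exponents that appear. The letter $\eps$ stands for an arbitrarily small positive number, and $\cM$ is the Hardy--Littlewood maximal operator. Fix
\[
K_1=300/\delta,\qquad K_2=2K_1/\delta,\qquad K=10K_2 .
\]

A \emph{frequency interval} is an interval $\omega=[c-5t,c+5t]$ with \emph{scale} $t\in2^\Z$ and centre $c\in t\Z$. It is \emph{lacunary at} $\xi\in\R$ if $5t<|c-\xi|\le Kt$, and \emph{strongly lacunary at} $\xi$ if $6t\le|c-\xi|\le Kt$. We write $\omega'\prec\omega$ if $|c'-c|+Kt'\le2t$. Let $\Delta_\omega$ be the multiplier operator with symbol $\varphi((\xi-c)/t)$, where $\varphi$ is real, smooth, supported in $[-3,3]$ and equal to one on $[-2,2]$.

A \emph{tile} is a pair $P=(I,\omega)$, where $I$ is an interval of length $1/t$ in the standard dyadic grid. We call $I$ the interval of the tile. With $c_I$ its centre, put $\chi_I(x)=(1+|x-c_I|^2/|I|^2)^{-1/2}$ and define
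\[
Ff(P)=\sup\big\{|\langle f,\phi\rangle|:\ \operatorname{supp}\widehat\phi\subset[c-3t,c+3t],\ |\phi|\le|I|^{-1}\chi_I^M\big\}.
\]
If $I\subset J$, then $\chi_J^{-4}$ is a polynomial bounded by $C\chi_I^{-4}$. Multiplication by it does not enlarge Fourier supports. Hence
\begin{equation}\label{loc}
Ff(P)\lesssim F(f\chi_J^4)(P)\qquad(I\subset J),
\end{equation}
with $M$ lowered by four on the right. We start with $M=20$ and suppress $M$ from the notation. The arguments of Section \ref{sec:sel} need only $M\ge10$, and at most two uses of \eqref{loc} precede them. An interval $I$ is \emph{$\alpha$-light} for a set $E$ if $\int_E\chi_I^4\le\alpha|I|$. Every interval is $2$-light, so we always assume $0<\alpha\le2$.

For a closed set $G\subset V$, let $\cW(G)$ be the following family of Whitney cubes. It consists of the products $Q=Q_1\times Q_2\times Q_3$ of frequency intervals of a common scale $t$, with centre $c\in t\Z^3$, for which some $\beta\in V$ satisfies
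\begin{equation}\label{whitney}
|\beta-c|\le t,\qquad16t\le\dist(\beta,G)\le96t .
\end{equation}
Thus $\dist(c,G)\le97t$. Every $v\in V$ has two coordinates of size at least $|v|/2$. Consequently,
\begin{equation}\label{twolac}
\text{for each $\gamma\in G$, at least two $Q_j$ are strongly lacunary at $\gamma_j$.}
\end{equation}

The model form comes from two nested Whitney decompositions. Let $\Gamma$ be a single curve, and for each $R\in\cW(\Gamma)$ let $\Gamma_R$ be a union of at most $n$ curves. A \emph{tri-tile} is a triple $s=(R,Q,I)$ such that $R\in\cW(\Gamma)$, $Q\in\cW(\Gamma_R)$, and, for each $j$, we have $Q_j\prec R_j$ and $s_j=(I,Q_j)$ is a tile.

\begin{proposition}[Bound of the model form]\label{model}
Let $2<r_1,r_2,r_3<\infty$ with $\theta=\sum_j1/r_j>1$. Let $|f_j|\le1_{E_j}$. Let $\bS$ be a finite set of tri-tiles whose intervals are $\alpha_j$-light for $E_j$, for each $j$. Then
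\[
\sum_{s\in\bS}|I_s|\prod_{j=1}^3Ff_j(s_j)\lesssim n^{2-\theta+\eps}\,\Big|\bigcup_{s\in\bS}I_s\Big|\prod_{j=1}^3\alpha_j^{1-1/r_j-\eps}.
\]
\end{proposition}

Section \ref{sec:main} deduces Theorem \ref{main} from this proposition. One cannot prove it by applying a maximal function bound for the bilinear Hilbert transform in each cube $R$. That leads to $\sum_R\prod_j\cM(\Delta_{R_j}f_j)$, which diverges for suitable chirps $f_j(x)=e^{i\lambda_jx^2}$. We measure the part of $f_j$ inside $R_j$ by a variation norm instead.

An \emph{array} is a non-negative function $a$ on frequency intervals. For an interval $B\subset\R$ and $2\le r\le\infty$, put
\[
S(a;B)^2=\sup_{\xi\in\R}\sum_{\substack{\omega\subset B\\ \omega\text{ lacunary at }\xi}}a(\omega)^2,\qquad
[a]_r=\sup\big\|(S(a;B_i))_i\big\|_{\ell^r},
\]
where the last supremum is over families of disjoint intervals $B_i$. This is a monotone norm. It decreases in $r$, and
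\begin{equation}\label{convex}
\sup a\le[a]_\infty,\qquad[a]_r\le[a]_{r_0}^{r_0/r}[a]_\infty^{1-r_0/r}\quad(r_0\le r).
\end{equation}

In Propositions \ref{select} and \ref{bessel} the setting is as follows. We have $|f|\le1_E$ and a finite set $\bP$ of tiles whose intervals are $\alpha$-light for $E$. One of these intervals is $[0,1)$, and it contains the others. For $x\in[0,1)$, let $a_x(\omega)=Ff(I,\omega)$ if there is a tile $(I,\omega)\in\bP$ with $x\in I$, and let $a_x(\omega)=0$ otherwise. For $\bQ\subset\bP$, the array $a_x|_\bQ$ is defined in the same way from $\bQ$.

A \emph{top} is a pair $(J,\xi)$, where $J$ is the interval of a tile in $\bP$ and $\xi\in\R$. A tile is \emph{$\lambda$-close} to it if $I\subset J$ and $|c-\xi|\le\lambda t$. A finite family of tops is an \emph{$N$-forest} if $\sum_{J\subset J'}|J|\lesssim N|J'|$ for all dyadic $J'$. Expanding integer powers of its counting function $\cN=\sum1_J$ gives $\|\cN\|_v\lesssim N$ for all $v<\infty$. The letter $N$ ranges over $1,2,4,\dots$.

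\begin{proposition}[Selection algorithm]\label{select}
There are $N$-forests $\bT_N$, increasing in $N$, with the following properties for $2<r<\infty$ and $1\le v<\infty$. Here $\bT_{1/2}=\varnothing$.
\begin{enumerate}
\item If $P\in\bP$ is not $7$-close to any top in $\bT_{N/2}$, then $Ff(P)\lesssim\alpha^{1-1/r}N^{-1/r}$.
\item Let $\bP_N$ be the set of tiles in $\bP$ which are not $(K+1)$-close to any top in $\bT_{N/2}$. Then
\[
\big\|[a_x|_{\bP_N}]_\infty\big\|_{L^v_x}\lesssim(N/\alpha)^\eps\alpha^{1-1/r}N^{-1/r}.
\]
\item $\big\|[a_x]_r\big\|_{L^v_x}\lesssim\alpha^{1-1/r-\eps}$.
\end{enumerate}
\end{proposition}

Let $\cV_rf(x)$ be the norm $[\,\cdot\,]_r$ of the array formed from all tiles whose interval contains $x$.

\begin{proposition}[Variation estimate]\label{variation}
For $2<r\le\infty$ and $r'<q<\infty$,
\[
\Big\|\Big(\sum_k(\cV_rf_k)^2\Big)^{1/2}\Big\|_q\lesssim\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_q .
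\]
\end{proposition}

The variation norms of $f$ on disjoint frequency intervals are summable in $\ell^r$ for $r>2$. To sum over the cubes $R$ we need $\ell^2$. The next proposition reaches this endpoint for intervals which are lacunary at the tops of a forest.

Fix $2<r\le\infty$. For a top $T=(J,\xi)$, let $\bP(\omega,J)$ consist of the tiles $(I,\omega')\in\bP$ with $\omega'\prec\omega$ and $I\subset J$. Put
\[
G_T(x)^2=\sum_{\omega\text{ strongly lacunary at }\xi}[a_x|_{\bP(\omega,J)}]_r^2 .
\]
Given an $N$-forest $\bT$ and $h\ge1$, let $\bP_h(\omega)$ consist of the tiles $(I,\omega')\in\bP$ with $\omega'\prec\omega$ for which there are at least $h$ tops $(J,\xi)\in\bT$ with $I\subset J$ and $\omega$ strongly lacunary at $\xi$. Put
\[
B_{r,h}(x)^2=\sup_{\mathcal D}\sum_{\omega\in\mathcal D}[a_x|_{\bP_h(\omega)}]_r^2,
\]
where $\mathcal D$ ranges over families of disjoint frequency intervals.

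\begin{proposition}[Bessel type estimate]\label{bessel}
For $2<r\le\infty$ and $1\le v<\infty$,
\begin{equation}\label{bessel1}
\big\|\max_{T\in\bT}G_T\big\|_v\lesssim(N/\alpha)^\eps\alpha^{1-1/r}.
\end{equation}
For $2\le v<r<\infty$,
\begin{equation}\label{bessel2}
\|B_{r,h}\|_v\lesssim(Nh/\alpha)^\eps(N/h)^{1/2-1/r}\alpha^{1-1/r}.
\end{equation}
\end{proposition}

In Section \ref{sec:model} we sort the tri-tiles by forests and split the cubes $R$ into two kinds. Those of the first kind carry few trees. Those of the second kind are almost disjoint in two coordinates, and they are summed by \eqref{bessel2}.

The selection algorithm is that of Lacey and Thiele \cite{LT97,LT00}. Proposition \ref{variation} is a square function relative of the variation norm Carleson theorem \cite{OSTTW} and of the embedding theorems in \cite{DT,DO}. Local estimates of the shape of Proposition \ref{model} were developed by Benea and Muscalu \cite{BM}. Sorting tiles by the number of tops above them goes back to Fefferman \cite{Fe}, and Lemma \ref{bisect} is the Rademacher--Menshov bisection. The new ingredients are Proposition \ref{bessel} and its use in Section \ref{sec:model}.

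\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{sec:main}

Let $G\subset V$ be closed and non-empty. Let $\eta_t$ be the indicator function of $\{\dist(\cdot,G)\ge32t\}$, convolved with a bump function of radius $16t$. Choose a smooth $\psi$ supported in $[-1,1]$ whose integer translates sum to one. The functions
\[
\psi_Q(\xi)=(\eta_t-\eta_{2t})(\xi)\prod_j\psi((\xi_j-c_j)/t),\qquad Q\in\cW(G),
\]
form a partition of unity on $V\setminus G$ with bounded overlap. On the support of $\psi_Q$ we have $|\xi-c|\le t$ and $\dist(\xi,G)\ge16t$. Also $|\partial^\alpha\psi_Q|\lesssim t^{-|\alpha|}$.

Apply this first to $\Gamma$. For $R\in\cW(\Gamma)$ choose $\beta$ as in \eqref{whitney}, so that \eqref{hyp} holds on the support of $\psi_R$. Form $\Gamma_R$ by adding $O(1)$ parallel lines to $\Gamma_\beta$, so that every point of this support is within $t_R/(K+1)$ of $\Gamma_R$. Now apply the partition to $\Gamma_R$. Almost everywhere,
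\begin{equation}\label{pieces}
m=\sum_{R\in\cW(\Gamma)}\ \sum_{Q\in\cW(\Gamma_R)}m\psi_R\psi_Q .
\end{equation}
In a non-zero term we have $(K+1)t_Q\le t_R$ and $|c_Q-c_R|\le t_R+t_Q$. Hence $Q_j\prec R_j$.

By \eqref{hyp}, the derivatives of this term of order $k\le100$ are $O(t^{-k})$, where $t=t_Q$. Its trilinear form is therefore at most a constant times
\[
\int_{\R^2}\frac{t^2}{(1+t|y|)^{100}}\int_\R\big|\Delta_{Q_1}f_1(x+y_1)\Delta_{Q_2}f_2(x+y_2)\Delta_{Q_3}f_3(x)\big|\,dx\,dy .
\]
For $x\in I$ we have $|\Delta_\omega f(x+y)|\lesssim(1+t|y|)^{20}Ff(I,\omega)$. So the last integral is $\lesssim\sum_{|I|=1/t}|I|\prod_jFf_j(I,Q_j)$. Each $R$ belongs to $\cW(\Gamma')$ for one of the $n_0$ curves $\Gamma'$ in $\Gamma$. If $m'$ is a finite partial sum of \eqref{pieces}, it follows that $\Lambda_{m'}$ is dominated by $n_0$ model sums, with $O(n)$ curves in each $\Gamma_R$.

Choose $1/r_j$ slightly below $\min(1/2,1-1/p_j)$. Then $\theta>1$, and $2-\theta$ is as close to $\kappa$ as we wish. For small $\eps$, the exponents $e_j=1-1/r_j-\eps$ exceed $\max(1/2,1/p_j)$. Given sets $E_j$ of finite positive measure, put
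\[
\Omega=\bigcup_{j=1,2}\{\cM1_{E_j}>C|E_j|/|E_3|\},\qquad E_3'=E_3\setminus\Omega .
\]
For large $C$ we have $|E_3'|\ge|E_3|/2$. Let $|f_1|,|f_2|,|f_3|$ be bounded by the indicator functions of $E_1,E_2,E_3'$.

Sort the tri-tiles by the least numbers $\alpha_j\in2^\Z$ such that their interval is $\alpha_j$-light for these three sets. The union $U_\alpha$ of the intervals in one class satisfies $|U_\alpha|\lesssim|E_j|/\alpha_j$ for each $j$, by the maximal theorem. Proposition \ref{model} gives
\begin{equation}\label{alphasum}
|\Lambda_{m'}(f_1,f_2,f_3)|\lesssim n^{\kappa+\eps}\sum_\alpha|U_\alpha|\prod_j\alpha_j^{e_j}.
\end{equation}
If $p\ge1$, we use $|U_\alpha|\lesssim\prod_j(|E_j|/\alpha_j)^{1/p_j}$.

Suppose $p<1$. For an interval $I$ in the class, let $d=1+\dist(I,\Omega^c)/|I|$. Then $\alpha_3\lesssim d^{-3}$, and $\alpha_j\lesssim d|E_j|/|E_3|$ for $j=1,2$. Hence $|E_j|/\alpha_j\gtrsim\alpha_3^{1/3}|E_3|$ for $j=1,2$, and
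\[
|U_\alpha|\lesssim\prod_{j=1,2}\Big(\frac{|E_j|}{\alpha_j}\Big)^{p/p_j}\lesssim\big(\alpha_3^{1/3}|E_3|\big)^{1/p_3}\prod_{j=1,2}\Big(\frac{|E_j|}{\alpha_j}\Big)^{1/p_j}.
\]
Here $1/p_3>-1/2$. In both cases every $\alpha_j$ appears in \eqref{alphasum} with a positive power. We obtain the bound $n^{\kappa+\eps}\prod_j|E_j|^{1/p_j}$.

Thus $T_{m'}$ is of restricted weak type, for an open set of pairs $(1/p_1,1/p_2)$ around the given one. The multilinear Marcinkiewicz interpolation theorem \cite{GLLZ} gives the strong bound, uniformly in $m'$. For Schwartz functions, $T_{m'}(f_1,f_2)$ converges pointwise to $T_m(f_1,f_2)$. Fatou's lemma proves Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Normalize the bounds on $\mu$ to be one. On one of the intervals $\pm[2^k,2^{k+1}]$, let $w(u)$ be the $s$-th power of the $s$-variation of $\mu$ to the left of $u$. Then $|\mu(u')-\mu(u)|^s\le w(u')-w(u)$ for $u<u'$. On each interval $\{l2^{-i}\le w<(l+1)2^{-i}\}$, replace $\mu$ by one of its values there. This gives a function $\mu_i$ with $O(2^i)$ steps for each $k$ and $|\mu-\mu_i|\le2^{-i/s}$. Put $\mu_{-1}=0$.

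Let $\Gamma$ be the graph of $A$. The level sets of $\xi_2-A(\xi_1)$ are translates of $\Gamma$, and $|\xi_2-A(\xi_1)|$ is comparable to $\dist(\xi,\Gamma)$. Hence the symbol formed from $2^{i/s}(\mu_i-\mu_{i-1})$ satisfies \eqref{hyp} up to a constant, with $n\lesssim2^i$. Its operator has norm $\lesssim2^{i(\kappa+\eps)}$. Since $\kappa<1/s$, we can sum over $i\ge0$, using $p$-th powers if $p<1$.

(b) For small $\delta$, the level lines of $\ell_1,\ell_2$ are curves. Let $\Gamma$ be the union of the two kernels. Each ball in Theorem \ref{main} meets $O(1)$ of the rectangles. Cut each rectangle by $O(2^i)$ lines in each direction, so that the measure has total variation at most $2^{-i}$ on every open strip between consecutive lines. Then $\mu$ oscillates by at most $2^{1-i}$ on each open cell. We conclude as in (a) with $s=1$.

(c) Apply (a) to $\sum_k\pm m_k$ and use Khintchine's inequality.
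\end{proof}

\section{Proof of Proposition \ref{select}: Selection Algorithm}\label{sec:sel}

For a dyadic interval $J$ and $\xi\in\R$, let $T^\pm(J,\xi)$ be the set of all tiles with $I\subset J$ and $4t\le\pm(c-\xi)\le(K+1)t$. Let $T(J,\xi)$ be the union of these two sets. For $1<u<\infty$,
\begin{equation}\label{tree}
\Big\|\Big(\sum_{P\in T(J,\xi)}Ff(P)^21_I\Big)^{1/2}\Big\|_u\lesssim\|f\chi_J^4\|_u .
\end{equation}
Indeed, by \eqref{loc}, $Ff(P)1_I$ is dominated by the maximal function of a smooth frequency projection of $f\chi_J^4$ to $[c-\frac72t,c+\frac72t]$. There are $O(1)$ such intervals of each scale, at distance comparable to $t$ from $\xi$. So \eqref{tree} follows from the Fefferman--Stein and Littlewood--Paley inequalities.

We use the following form of the John--Nirenberg inequality.

\begin{lemma}\label{JN}
Fix a monotone seminorm on functions on $\bP$. Let $H_J(x)$ be the seminorm of $P\mapsto Ff(P)1_{x\in I\subset J}$. Suppose $\|H_J\|_1\le\lambda|J|$ whenever $J$ is the interval of a tile in $\bP$. Then $\|H_J\|_v\lesssim\lambda|J|^{1/v}$ for all dyadic $J$ and $v<\infty$.
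\end{lemma}

\begin{proof}
The hypothesis extends to every dyadic $J$ by passing to the maximal tile intervals in $J$. Consider the maximal dyadic $J'\subset J$ for which the tiles with $J'\subset I\subset J$ have seminorm greater than $2\lambda$. They cover at most half of $J$, and $H_J\le2\lambda+\sum_{J'}H_{J'}$. Iteration gives $|\{H_J>2k\lambda\}|\le2^{-k}|J|$.
\end{proof}

Split $\bP$ into $O(1)$ \emph{sparse} sets. In a sparse set, different scales have ratio at least $100K$, and different centres of the same scale $t$ are more than $20t$ apart. It suffices to treat each sparse set and take the union of the forests. For $\bQ\subset\bP$, put
\[
\size(\bQ)^2=\sup_{\text{tops }(J,\xi)}\frac1{|J|}\sum_{P\in\bQ\cap T(J,\xi)}|I|\,Ff(P)^2 .
\]
Then $Ff(P)\le\size(\bQ)$ for $P\in\bQ$. By \eqref{tree}, $\size(\bP)\lesssim\alpha^{1/2}$.

\begin{lemma}\label{sizelemma}
Let $\bQ\subset\bP$ be sparse with $\size(\bQ)\le\mu$. There is a family of tops such that $\sum_{J\subset J_0}|J|\lesssim\alpha\mu^{-2}|J_0|$ for all dyadic $J_0$, and such that the tiles of $\bQ$ which are not $(K+1)$-close to any of these tops have size at most $\mu/\sqrt2$.
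\end{lemma}

\begin{proof}
Suppose there is a top for which the set $S$ of remaining tiles in $T^+(J,\xi)$ satisfies $\sum_S|I|Ff(P)^2\ge\mu^2|J|/4$. Choose such a top with $\xi$ maximal. This is possible because there are finitely many tiles and the conditions on $\xi$ are closed. Record $S$, remove all tiles $(K+1)$-close to the top, and repeat. When this stops, do the same with $T^-$ and $\xi$ minimal. The remainder has the required size.

By symmetry, it is enough to prove the packing bound for the first stage. We may assume that $J_0$ is the interval of a tile. Let $S,S'$ be recorded sets with tops $(J,\xi),(J',\xi')$. For $P\in S$ and $P'\in S'$ we claim that
\begin{equation}\label{disjoint}
t<t'\ \text{ and }\ |c-c'|\le\tfrac72t'\quad\Longrightarrow\quad I'\cap J=\varnothing .
\end{equation}
Indeed, sparseness gives $|\xi-c'|<4t'$. Hence $\xi>c'-4t'\ge\xi'$, so $S$ was chosen before $S'$. If $I'$ met $J$, it would lie in $J$, and $P'$ would have been removed together with $S$.

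Fix $P\in S$. Consider the recorded tiles $P'$ with $t'>t$ and $|c-c'|\le3t+3t'$. By \eqref{disjoint}, their intervals lie outside $J$. These intervals are also pairwise disjoint. Two such tiles of equal scale have the same centre by sparseness, and \eqref{disjoint} applies to two of different scales.

Let $X=\sum|I|Ff(P)^2$, summed over the recorded sets with $J\subset J_0$. Then $X\ge\frac14\mu^2\sum_{J\subset J_0}|J|$. Choose admissible functions $\phi_P$ with $\langle f,\phi_P\rangle\ge Ff(P)/2$, and put $\psi_P=\chi_{J_0}^{-4}\phi_P$. Then
\begin{equation}\label{TT}
X^2\le4\|f\chi_{J_0}^4\|_2^2\,\Big\|\sum|I|Ff(P)\psi_P\Big\|_2^2 .
\end{equation}
For $t\le t'$ we have $|\langle\psi_P,\psi_{P'}\rangle|\lesssim|I|^{-1}\chi_I^6(c_{I'})$, and the inner product vanishes unless $|c-c'|\le3t+3t'$. Expand the last square in \eqref{TT}. The pairs with $t=t'$ contribute $O(X)$. By the previous paragraph, the other pairs contribute at most a constant times
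\[
\mu^2\sum_S\sum_{P\in S}\int_{\R\setminus J}\chi_I^6\lesssim\mu^2\sum_S|J|\lesssim X .
\]
Here we used that $O(1)$ tiles of $S$ share an interval. Hence $X\lesssim\|f\chi_{J_0}^4\|_2^2\le\alpha|J_0|$.
\end{proof}

Apply Lemma \ref{sizelemma} successively with $\mu=C(\alpha/N)^{1/2}$ for $N=1,2,4,\dots$. Step $N$ selects an $N$-forest $\bT^N$, with counting function $\cN$, and removes a set $\bQ_N$ of tiles. Every tile with $Ff(P)>0$ is eventually removed.

Fix $u>1$ close to one and put $\nu_N=\min(\alpha^{1/u},(\alpha/N)^{1/2})$. Then
\begin{equation}\label{nu}
\nu_N\lesssim\alpha^{1-1/r-\eps}N^{-1/r}\qquad(r\ge2).
\end{equation}
Since $Ff(P)\le\alpha$ for all $P\in\bP$, we have $Ff(P)\lesssim\nu_N$ on $\bQ_N$. Define
\[
g_N=\max_{(J,\xi)\in\bT^N}\Big[\nu_N1_J+\Big(\sum_{P\in\bQ_N\cap T(J,\xi)}Ff(P)^21_I\Big)^{1/2}\Big].
\]
Lemma \ref{JN} applies with the bound from \eqref{tree} and with the bound on the size. It shows that each bracket has $L^v$ norm $\lesssim\nu_N|J|^{1/v}$. Hence $\|g_N\|_v\lesssim N^{1/v}\nu_N$. We claim that
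\begin{equation}\label{pointwise}
[a_x|_{\bQ_N}]_\infty\lesssim g_N(x),\qquad[a_x|_{\bQ_N}]_2\lesssim\cN(x)^{1/2}g_N(x).
\end{equation}

For the first bound, consider the tiles of $\bQ_N$ with $x\in I$ which are lacunary at a given point $\eta$. Take one of least scale $t_0$. It is $(K+1)$-close to a top $(J,\xi)\in\bT^N$, so $|\xi-\eta|\le(2K+1)t_0$. There are $O(1)$ tiles of scale $t_0$ under consideration. By sparseness, all the others belong to $T(J,\xi)$.

For the second bound, take disjoint intervals $B_i$. At most $\cN(x)$ of them contain the frequency of a top in $\bT^N$ with $x\in J$. For these we use the first bound. A tile of $\bQ_N$ with $x\in I$ and with $\omega$ inside any other $B_i$ is $(K+1)$-close to a top $(J,\xi)$ with $\xi\notin\omega$. It therefore belongs to $T(J,\xi)$. The squares of all these coefficients sum to at most $\cN(x)g_N(x)^2$. This proves \eqref{pointwise}.

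Let $\bT_N$ be the union of the $\bT^{N'}$ with $N'\le N$. Then $[a_x|_{\bP_N}]_\infty\lesssim\sum_{N'\ge N}g_{N'}(x)$. For large $v$, statement (2) follows from \eqref{nu}, and then it holds for all $v$.

By \eqref{convex} and \eqref{pointwise}, $[a_x|_{\bQ_N}]_r\lesssim\cN(x)^{1/r}g_N(x)$. This has $L^v$ norm $\lesssim N^{1/r+\eps}\nu_N$. Use \eqref{nu} with $r$ slightly decreased and sum over $N$ to obtain (3).

Finally, run the same selection with $K$ replaced by $6$, and add the resulting tops to the forests $\bT_N$. This preserves (2). A tile as in (1) now satisfies $Ff(P)\lesssim\min(\alpha,(\alpha/N)^{1/2})$, which proves (1).

\section{Proof of Proposition \ref{variation}: Variation Estimate}

We may assume $r<\infty$. By monotone convergence, we may define $\cV_r$ using a finite set of tiles.

Let $|f|\le1_E$. Sort the tiles by the least $\alpha\in2^\Z$ for which their interval is $\alpha$-light. The intervals in one class cover a set of measure $\lesssim|E|/\alpha$. Apply Proposition \ref{select}(3), rescaled, to each maximal interval in the class. For $q>r'$ this gives
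\[
\|\cV_rf\|_q\lesssim\sum_{\alpha\le2}\alpha^{1-1/r-\eps}(|E|/\alpha)^{1/q}\lesssim|E|^{1/q}.
\]
Since $\cV_r$ is sublinear, interpolation shows that it is bounded on $L^q$ for $r'<q<\infty$.

Fix $r'<u<\min(2,q)$. For dyadic $J$, let $\cV_{r,J}$ be defined using only the tiles with $I\subset J$. By \eqref{loc},
\begin{equation}\label{Vloc}
\|\cV_{r,J}f\|_u\lesssim\|f\chi_J^4\|_u ,
\end{equation}
and the same holds with $2$ in place of $u$. The remaining tiles contribute a constant array on $J$. So on $J$ the function $\cV_rf$ differs from a constant by at most $\cV_{r,J}f$. Its dyadic sharp function is therefore $\lesssim(\cM|f|^u)^{1/u}$.

By the weighted Fefferman--Stein sharp function inequality, $\cV_r$ is bounded on $L^z(w)$ for all $z>u$ and $w\in A_{z/u}$. Apply vector-valued Rubio de Francia extrapolation \cite{CMP} to the pairs $((\cV_rf)^u,|f|^u)$ in $L^{q/u}(\ell^{2/u})$. This gives the proposition.

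\section{Proof of Proposition \ref{bessel}: Bessel Type Estimate}

If $\omega'\prec\omega$, then $Fg(I,\omega')=F(\Delta_\omega g)(I,\omega')$ for every $g$. By \eqref{loc}, every top $T=(J,\xi)$ therefore satisfies
\[
G_T^2\lesssim\sum_{\omega\text{ strongly lacunary at }\xi}\big(\cV_r\Delta_\omega(f\chi_J^4)\big)^2 .
\]
Take $q$ slightly larger than $r'$. Proposition \ref{variation} and the Littlewood--Paley inequality give $\|G_T\|_q\lesssim(\alpha|J|)^{1/q}$. By Lemma \ref{JN}, applied for fixed $\xi$, we get $\|G_T\|_v\lesssim\alpha^{1/q}|J|^{1/v}$ for all $v<\infty$. Summing $v$-th powers over $\bT$ with $v$ large proves \eqref{bessel1}.

Fix $x$ and $\omega$. Among the tiles of $\bP_h(\omega)$ with $x\in I$, take one with the largest interval. It provides $h$ tops $(J,\xi)$ at which $\omega$ is strongly lacunary. For each of them, all these tiles lie in $\bP(\omega,J)$. Hence $hB_{r,h}^2\le\sum_TG_T^2\le\cN\max_TG_T^2$. With $r=\infty$, \eqref{bessel1} gives
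\begin{equation}\label{Binfty}
\|B_{\infty,h}\|_v\lesssim(N/\alpha)^\eps(N/h)^{1/2}\alpha\qquad(v<\infty).
\end{equation}
The other endpoint is the main estimate of this section.

\begin{lemma}\label{endpoint}
For every $r_0>2$ we have $\|B_{r_0,1}\|_2^2\lesssim(N/\alpha)^\eps\alpha$.
\end{lemma}

\begin{proof}
Fix $r_0'<u<2$, and then take $\rho\in(2,r_0)$ very close to $2$. Put $Z=2N/\alpha$, $\tilde f=f\chi_{[0,1)}^4$ and $g_\omega=\Delta_\omega\tilde f$. Then $|g_\omega|\lesssim1$ and $\|\tilde f\|_\rho^\rho\le\alpha$.

For $y\in\R$, let $A(y)$ be the set of frequencies of the tops $(J,\xi)\in\bT$ for which $y$ lies in the concentric dilate $ZJ$. For $w\ge0$ we have $\int_{ZJ}w\le Z\int_J\cM w$. By duality, the cardinality $|A(y)|$ has $L^1$ and $L^2$ norms $\lesssim ZN\le Z^2$.

Write $g_\omega=g_\omega^1+g_\omega^2+g_\omega^3$ by restricting $g_\omega$ to the following three sets of points $y$:
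\begin{enumerate}
\item $\omega$ is strongly lacunary at a point of $A(y)$, and $\omega\cap A(y)=\varnothing$;
\item $\omega$ is strongly lacunary at a point of $A(y)$, and $\omega\cap A(y)\ne\varnothing$;
\item $\omega$ is not strongly lacunary at any point of $A(y)$.
\end{enumerate}
Let $b_\omega(x)=[a_x|_{\bP_1(\omega)}]_{r_0}$. Let $b_\omega^i$ be the same quantity with $f$ replaced by $g_\omega^i$. By \eqref{loc}, $b_\omega\lesssim b_\omega^1+b_\omega^2+b_\omega^3$. Hence
\begin{equation}\label{three}
B_{r_0,1}^2\lesssim\sum_\omega(b_\omega^1)^2+\sup_{\mathcal D}\sum_{\omega\in\mathcal D}\min(b_\omega,b_\omega^2)^2+\sum_\omega(b_\omega^3)^2 .
\end{equation}

\emph{The first term.} In case (1), $\omega$ lies in one of the $|A(y)|+1$ components of $\R\setminus A(y)$. It is lacunary at the nearer endpoint of that component. By H\"older's inequality over the components,
\[
\sum_\omega|g_\omega^1(y)|^2\lesssim|A(y)|^{1-2/\rho}\,\cV_\rho\tilde f(y)^2 .
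\]
Use the boundedness of $\cV_{r_0}$ on $L^2$, then H\"older's inequality, and then the boundedness of $\cV_\rho$ on $L^\rho$. This gives
\[
\sum_\omega\|b_\omega^1\|_2^2\lesssim\sum_\omega\|g_\omega^1\|_2^2\lesssim Z^{2(1-2/\rho)}\alpha^{2/\rho}\lesssim Z^\eps\alpha .
\]

\emph{The second term.} In case (2), there are $\xi,\xi'\in A(y)$ with $\xi'\in\omega$ and $t\le|\xi-\xi'|\le(K+5)t$. Each pair $\xi,\xi'$ arises from $O(1)$ intervals $\omega$. Since $\cV_{r_0}$ is bounded on $L^u$,
\[
\sum_\omega\|b_\omega^2\|_u^u\lesssim\int|A(y)|^2\,dy\lesssim Z^4 .
\]
On the other hand, the intervals in $\mathcal D$ are disjoint and $\rho<r_0$. The definition of the variation norm gives $\sum_{\omega\in\mathcal D}b_\omega^\rho\lesssim(\cV_\rho\tilde f)^\rho$, and the right side has integral $\lesssim\alpha$.

Write $2=(1-\tau)\rho+\tau u$. By H\"older's inequality in $\omega$ and in $x$, the second term in \eqref{three} has integral $\lesssim\alpha^{1-\tau}Z^{4\tau}$. As $\rho\to2$ with $u$ fixed, we have $\tau\to0$. So this is again $\lesssim Z^\eps\alpha$.

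\emph{The third term.} We have $(b_\omega^3)^2\le\sum(\cV_{r_0,J}g_\omega^3)^2$, summed over the tops $(J,\xi)\in\bT$ such that $\omega$ is strongly lacunary at $\xi$ and has scale $t\ge1/|J|$. For these tops, $g_\omega^3$ vanishes on $ZJ$. By \eqref{Vloc} with exponent $2$,
\[
\sum_\omega\|b_\omega^3\|_2^2\lesssim\sum_{(J,\xi)\in\bT}\int_{\R\setminus ZJ}\chi_J^8\sum_\omega|g_\omega|^2,
\]
where the inner sum has the same restrictions on $\omega$. By \eqref{tree} and $|\tilde f|\le1$, the inner sum has average $O(1)$ on every dyadic interval of length $|J|$. The right side is thus $\lesssim Z^{-4}\sum|J|\lesssim Z^{-4}N\lesssim\alpha$.
\end{proof}

Let $\eta=r_0/r$ with $r_0$ close to $2$. By \eqref{convex} and H\"older's inequality,
\[
B_{r,h}\le B_{r_0,1}^{\eta}B_{\infty,h}^{1-\eta}.
\]
Since $v<r$, we may assume $\eta/2<1/v$. Lemma \ref{endpoint}, \eqref{Binfty} and H\"older's inequality give
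\[
\|B_{r,h}\|_v\lesssim(N/\alpha)^\eps(N/h)^{(1-\eta)/2}\alpha^{1-\eta/2}.
\]
As $\eta/2$ is arbitrarily close to $1/r$, this proves \eqref{bessel2}.

\section{Proof of Proposition \ref{model}: Bound of the Model Form}\label{sec:model}

Discard the tri-tiles with $\prod_jFf_j(s_j)=0$. We treat each maximal interval separately. After a translation and a dyadic dilation, it is $[0,1)$. Apply Proposition \ref{select} to $f_j$ and $\{s_j:s\in\bS\}$. We add an index $j$ to the resulting objects, as in $a_{j,x}$, $\bT_{j,N}$ and $\bP_{j,N}$.

\subsection*{Sorting the tri-tiles}
Let a cube have scale $t$ and centre $c$, and let $\Gamma'$ be a curve with $\dist(c,\Gamma')\le97t$. Consider the arc
\[
\Omega^N=\{\gamma\in\Gamma':|\gamma_1-c_1|\le(K_1+1/N)t\}.
\]
By \eqref{curve} and the choice of $K_1,K_2$, each $\pi_j\Omega^N$ is an interval, and
\begin{equation}\label{arc1}
[c_j-7t,c_j+7t]\subset\pi_j\Omega^N\subset[c_j-K_2t,c_j+K_2t].
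\end{equation}
Moreover, for $N\ge2$,
\begin{equation}\label{arc2}
\pi_j\Omega^N+[-\delta t/N,\delta t/N]\subset\pi_j\Omega^{N/2}.
\end{equation}
We use only these properties, which are symmetric in the three coordinates.

For $s=(R,Q,I)$, choose a curve $\Gamma_s$ of $\Gamma_R$ within $97t_Q$ of $c_Q$. Let $\Omega_s^N$ be the arc for $Q$ and $\Gamma_s$. The \emph{class} of $s$ is the least $N$ for which there are an index $j$ and a top $(J,\xi)\in\bT_{j,N}$ with
\begin{equation}\label{attach}
I\subset J,\qquad\xi\in\pi_j\Omega_s^N .
\end{equation}
It exists by Proposition \ref{select}(1) and \eqref{arc1}.

Fix $N$ and write $\Omega_s=\Omega_s^N$. By symmetry, it suffices to treat the tri-tiles of class $N$ for which \eqref{attach} holds with $j=3$. Let $\bS_x$ be the set of those with $x\in I$. Put $\bT=\bT_{3,N}$, with counting function $\cN$. For $\bS'\subset\bS_x$, write
\[
\Sigma(\bS')=\sum_{s\in\bS'}\prod_jFf_j(s_j),\qquad a_j'=a_{j,x}|_{\{s_j:s\in\bS'\}}.
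\]
With $\tau=1-1/r_1-1/r_2>0$, we shall prove
\begin{equation}\label{goal}
\int_0^1\Sigma(\bS_x)\,dx\lesssim N^\eps\prod_j\alpha_j^{1-1/r_j-\eps}\cdot
\begin{cases}
n^\tau N^{1-1/r_3},&N\le n,\\
nN^{1-\theta},&N>n.
\end{cases}
\end{equation}
Both expressions in the brace equal $n^{2-\theta}$ at $N=n$, and they decay geometrically away from it. So summing \eqref{goal} over $N$ proves the proposition.

Define
\[
\sigma_j(x)=[a_{j,x}|_{\bP_{j,N}}]_\infty+\log(2N)\,\alpha_j^{1-1/r_j}N^{-1/r_j}.
\]
By Proposition \ref{select}(2), for all $v<\infty$,
\begin{equation}\label{sigma}
\|\sigma_j\|_{L^v([0,1))}\lesssim(N/\alpha_j)^\eps\alpha_j^{1-1/r_j}N^{-1/r_j}.
\end{equation}

\begin{lemma}\label{small}
Let $\bS'\subset\bS_x$. If the intervals $\pi_j\Omega_s$ with $s\in\bS'$ have a common point $\eta$, then $[a_j']_\infty\lesssim\sigma_j(x)$.
\end{lemma}

\begin{proof}
Let $s^*\in\bS'$ have the largest scale $t^*$, and so the smallest interval. Suppose that $(J,\xi)\in\bT_{j,N/2}$ and that $J$ contains the interval of some $s\in\bS'$. Then $J$ contains the interval of $s^*$. Since $s^*$ has class $N$, \eqref{arc2} gives $|\xi-\eta|>\delta t^*/N$. By \eqref{arc1}, every tile $s_j$ of scale $t\le\delta t^*/(3KN)$ therefore belongs to $\bP_{j,N}$.

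There are $O(\log2N)$ other tiles $s_j$. By \eqref{arc1} and the definition of class, none is $7$-close to a top in $\bT_{j,N/2}$. Proposition \ref{select}(1) bounds each of them.
\end{proof}

\subsection*{One Whitney cube}

\begin{lemma}\label{bisect}
Let a family of intervals in $\R$ be given, each meeting a fixed set $Y$ of $h$ points. The family can be divided into at most $h$ groups, arranged in generations $i$ with $1\le2^i\le h$, as follows. Generation $i$ has at most $2^i$ groups. The intervals in a group share a point of $Y$. The unions of different groups in one generation are disjoint.
\end{lemma}

\begin{proof}
Generation zero is the group of intervals containing the median of $Y$. Every other interval lies strictly on one side of the median. Repeat on each side.
\end{proof}

The lemma applies equally to arcs of a curve.

\begin{lemma}\label{onecube}
Let the tri-tiles in $\bS'\subset\bS_x$ have the same cube $R$. Suppose that every $\pi_3\Omega_s$ with $s\in\bS'$ meets a fixed set $H$ of at most $h$ points. Then
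\begin{align}
\Sigma(\bS')&\lesssim nh\,\sigma_1(x)\sigma_2(x)\sigma_3(x),\label{cube1}\\
\Sigma(\bS')&\lesssim\min(nh^\tau,hn^\tau)\,[a_1']_{r_1}[a_2']_{r_2}\,\sigma_3(x).\label{cube2}
\end{align}
\end{lemma}

\begin{proof}
Suppose first that a subset $\bS''\subset\bS'$ satisfies $|c_Q-\gamma|\le Kt_Q$ for one point $\gamma\in\Gamma_R$. It has $O(1)$ members of each scale. By \eqref{twolac}, each member has two indices with $Q_j$ lacunary at $\gamma_j$. We use Cauchy--Schwarz for these two and the supremum for the third. This gives
\begin{equation}\label{treeest}
\Sigma(\bS'')\lesssim\prod_j[a_j'']_\infty .
\end{equation}

Now split $\bS'$ into $n$ parts according to the curve $\Gamma_s$. In one part, apply Lemma \ref{bisect} to the arcs $\Omega_s$ and the points of the curve with $\gamma_3\in H$. By \eqref{arc1}, each group satisfies \eqref{treeest}. Lemma \ref{small} applies to it for all three indices. This proves \eqref{cube1}.

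Alternatively, use Lemma \ref{small} only for $j=3$. For $j=1,2$, the intervals $Q_j$ of a group lie in the union $B_j$ of its intervals $\pi_j\Omega_s$. So the group contributes
\[
\lesssim S(a_1';B_1)\,S(a_2';B_2)\,\sigma_3(x).
\]
For fixed $j$, the intervals $B_j$ in one generation are disjoint. By H\"older's inequality, generation $i$ contributes $\lesssim2^{i\tau}[a_1']_{r_1}[a_2']_{r_2}\sigma_3(x)$. Summing over generations and curves gives \eqref{cube2} with the factor $nh^\tau$.

For the factor $hn^\tau$, it suffices to treat $H=\{\xi\}$. There are at most $n$ points $\gamma\in\Gamma_R$ with $\gamma_3=\xi$. For $s\in\bS'$ with $c=c_Q$ and $t=t_Q$, the interval $U_s=[c_1-2K_2t,c_1+2K_2t]$ contains the first coordinate of one of them.

We have $|c_1+c_2+c_3|\le3t$ and $|c_3-\xi|\le K_2t$. It follows that $Q_1\subset U_s$ and $Q_2\subset-\xi-U_s$. It also follows that $|c-\gamma|\le Kt$ whenever $\gamma\in V$, $\gamma_1\in U_s$ and $\gamma_3=\xi$. Apply Lemma \ref{bisect} to the intervals $U_s$ and the first coordinates of these $n$ points. The argument of the previous paragraph applies again, using Lemma \ref{small} with $\eta=\xi$.
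\end{proof}

\subsection*{Summing over Whitney cubes}
Say that a top $(J,\xi)\in\bT$ \emph{serves} $R$ if $|\xi-(c_R)_3|\le2t_R$. If $s=(R,Q,I)$ satisfies \eqref{attach} with this top and $j=3$, then the top serves $R$, by \eqref{arc1} and $Q_3\prec R_3$.

Let $\gamma(\xi)$ be the point of $\Gamma$ with third coordinate $\xi$. Let $\Omega_R$ be the arc $\Omega^1$ for $R$ and $\Gamma$. If $(J,\xi)$ serves $R$, then $\gamma(\xi)\in\Omega_R$. Moreover, by \eqref{twolac},
\begin{equation}\label{serve}
R_j\text{ is strongly lacunary at }\gamma_j(\xi)\qquad(j=1,2).
\end{equation}
For $j=1,2$ we apply Proposition \ref{bessel} to $f_j$, the exponent $r_j$, and the $N$-forest of tops $(J,\gamma_j(\xi))$. Call the resulting functions $G_{j,T}$ and $B_{j,h}$. By \eqref{curve}, a frequency interval is the $j$-th side of $O(1)$ cubes $R\in\cW(\Gamma)$.

\emph{The case $N\le n$.} For each $T\in\bT$ and each $R$, apply \eqref{cube2} with $h=1$ to the tri-tiles which satisfy \eqref{attach} with $T$. By \eqref{serve} and Cauchy--Schwarz in $R$,
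\[
\Sigma(\bS_x)\lesssim n^\tau\sigma_3\sum_{T\in\bT}G_{1,T}G_{2,T}\le n^\tau\sigma_3\,\cN\max_TG_{1,T}\max_TG_{2,T}
\]
at the point $x$. Now \eqref{goal} follows from \eqref{sigma}, \eqref{bessel1} and H\"older's inequality.

\emph{The case $N>n$.} Fix $x$ and put $L=\log(2+\cN(x))$. Consider the cubes $R$ that occur in $\bS_x$. Apply Lemma \ref{bisect} to their arcs $\Omega_R$ and the points $\gamma(\xi)$ with $(J,\xi)\in\bT$ and $x\in J$. There are $O(L)$ generations.

Let $\gamma$ be the common point of the group containing $R$. Call $R$ \emph{exceptional} if $R_3$ is strongly lacunary at $\gamma_3$, and \emph{regular} otherwise. For regular $R$, \eqref{twolac} shows that $R_1$ and $R_2$ are strongly lacunary at $\gamma_1$ and $\gamma_2$.

Intervals which are strongly lacunary at one point have bounded overlap. Also $R_j\subset\pi_j\Omega_R$, so different groups in a generation have disjoint $j$-th sides. Hence the sides $R_3$ of the exceptional cubes have overlap $O(L)$. The same holds for the sides $R_1$, and for the sides $R_2$, of the regular cubes.

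In particular, each top serves $O(L)$ exceptional cubes. Apply \eqref{cube1} in each exceptional $R$, with $H$ the set of frequencies of the tops which serve $R$ and have $x\in J$. The exceptional cubes contribute
\begin{equation}\label{exc}
\lesssim nL\,\cN\sigma_1\sigma_2\sigma_3 .
\end{equation}

For regular $R$, sort the tri-tiles by the power of two $h$ such that the number of tops which serve $R$ and have $I\subset J$ lies in $[h,2h)$. Thus $1\le h\le\cN(x)$. For fixed $R$ and $h$, the tops counted for the smallest interval include those counted for all the others. So \eqref{cube2} applies with $2h$ points.

By \eqref{serve}, the tiles $s_j$ of these tri-tiles belong to the set $\bP_h(R_j)$ in the definition of $B_{j,h}$, for $j=1,2$. A finite family of intervals with overlap $O(L)$ is a union of $O(L)$ disjoint families. By Cauchy--Schwarz in $R$, the regular cubes therefore contribute
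\begin{equation}\label{reg}
\lesssim nL\,\sigma_3\sum_{h\le\cN(x)}h^\tau B_{1,h}B_{2,h}.
\end{equation}

It remains to integrate. By \eqref{sigma} and $\|\cN\|_v\lesssim N$, the integral of \eqref{exc} satisfies \eqref{goal}. For \eqref{reg}, fix $2<v<\min(r_1,r_2)$. By \eqref{bessel2},
\[
h^\tau\|B_{1,h}B_{2,h}\|_{v/2}\lesssim(Nh)^\eps N^\tau\prod_{j=1,2}\alpha_j^{1-1/r_j-\eps}.
\]
Replace the condition $h\le\cN(x)$ by the factor $(\cN(x)/h)^{2\eps}$, which makes the sum over $h$ converge. Since $v/2>1$, H\"older's inequality and \eqref{sigma} control the remaining factor $L\cN^{2\eps}\sigma_3$. Finally $\tau-1/r_3=1-\theta$. This proves \eqref{goal}, and with it Proposition \ref{model}.

\section{Sharpness and the H\"ormander condition}\label{sec:sharp}

\subsection*{Failure at $s=2$}
Let $\mu(u)=u^{-1}e^{\pi iu^2/2}$ for $u\ge1$, and $\mu(u)=0$ otherwise. On $[2^k,2^{k+1}]$ with $k\ge0$ we have $|\mu|\le2^{-k}$ and $|\mu'|\lesssim1$. So the $2$-variations are uniformly bounded.

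Let $m(\xi)=\mu(\xi_1-\xi_2)$ and $\lambda=(1,1,-\frac12)$. On $V$ we have $\sum_j\lambda_j\xi_j^2=\frac12(\xi_1-\xi_2)^2$. For large $L$, put
\[
\widehat f_j(\xi)=\exp(-\pi\xi^2/L^2-\pi i\lambda_j\xi^2).
\]
The integrand of $\Lambda_m$ is non-negative, and $\Lambda_m(f_1,f_2,f_3)\gtrsim L\log L$. On the other hand, $|f_j(x)|\lesssim e^{-cx^2/L^2}$. For $p\ge1$ this gives $\prod_j\|f_j\|_{p_j}\lesssim L$. Hence $\mathcal C(m)=\infty$ for all exponents with $p\ge1$.

\subsection*{The exponent $\kappa$}
Let $\lambda_j=n$ if $1/p_j\le1/2$, and $\lambda_j=0$ otherwise. Let $\psi\ge0$ be a fixed bump function supported away from $\Gamma$. Put
\[
m(\xi)=\psi(\xi)\exp\Big(\pi i\sum_j\lambda_j\xi_j^2\Big),\qquad\widehat f_j(\xi)=\exp(-\pi(1+i\lambda_j)\xi^2).
\]
Up to a constant, $m$ satisfies \eqref{hyp} with $O(n)$ parallel lines of spacing $1/n$. We have $\Lambda_m(f_1,f_2,f_3)\gtrsim1$. If $\lambda_j=n$, then $|f_j(x)|\lesssim n^{-1/2}e^{-cx^2/n^2}$. Since $\sum_j(1/2-1/p_j)_+=\kappa$, this gives $\mathcal C(m)\gtrsim n^\kappa$ for $p\ge1$.

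For $p<1$, the function $g=T_m(f_1,f_2)$ satisfies $\|g\|_1\gtrsim n^{1/2}$, by pairing with $f_3$. Also $\|g\|_2\lesssim1$, by Plancherel. H\"older's inequality gives $\|g\|_p\gtrsim n^{1/p-1/2}$, and again $\mathcal C(m)\gtrsim n^\kappa$.

\subsection*{The H\"ormander condition}
Suppose, as in \cite{CHL}, that the rescaled restrictions of $m$ to Whitney balls are bounded in $H^\sigma$, where $1<\sigma\le2$. Expand each of them in compactly supported $C^{100}$ wavelets, normalized in $L^\infty$. In generation $i\ge0$, the number of coefficients of size about $\lambda\in2^\Z$ is at most
\[
n_{i,\lambda}=C\min(4^i,\lambda^{-2}4^{-i(\sigma-1)}).
\]
Draw one line parallel to $(1,1,-2)$ through the support of each of these wavelets. Multiply these terms by $\psi_R$ and sum over $R\in\cW(\Gamma)$. The result is $O(\lambda)$ times a symbol satisfying \eqref{hyp} with $O(n_{i,\lambda})$ curves. In the local $L^2$ range, Theorem \ref{main} therefore gives
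\[
\mathcal C(m)\lesssim\sum_{i\ge0}\ \sum_{\lambda:\,n_{i,\lambda}\ge1}\lambda\,n_{i,\lambda}^{1/2+\eps}\lesssim\sum_{i\ge0}(i+1)2^{-i(\sigma-1-2\eps)}<\infty .
\]

\end{document}
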